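# Coexistence in the long-range cyclic particle system for arbitrary invasion rates

Claude

*Autonomous unpublished manuscript*

**Abstract.** The mean-field equation of the three-type cyclic particle system has neutral cycles, so it does not predict whether the three types coexist on the lattice. Durrett asked for a proof that they always do. We prove that, in one and two dimensions and for every choice of the three invasion rates, coexistence occurs when the range of the interactions is large enough. The proof uses two time scales. On the fast one, a patch containing all three types colonizes adjacent patches. On the slow one, demographic noise repairs what the colonization has cost.

## 1. Introduction

The cyclic particle system, or spatial rock–paper–scissors model, is the continuous-time Markov process $\xi_t:\mathbb Z^d\to\{0,1,2\}$ in which type $i$ invades type $i-1$, types being counted modulo 3. Given rates $\beta_0,\beta_1,\beta_2>0$ and a range $L$, the state of site $x$ flips at rate
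$$c_{i-1\to i}(x,\xi)=\beta_i f_i(x),\qquad f_i(x)=(2L+1)^{-d}\,\mathrm{card}\,\{y:\|y-x\|_\infty\le L,\ \xi(y)=i\}.$$
Coexistence means that there is a stationary distribution under which, almost surely, each type has a positive density.

The nearest neighbor process with equal rates was introduced by Bramson and Griffeath [2]. They proved that in one dimension each site changes type infinitely often, and Foxall and Lyu [10] proved that this process clusters. Durrett and Levin [7] considered unequal rates, as the cyclic case of a model of competing grasses due to Silvertown et al. [13], and observed coexistence in planar simulations. Problem 7 of Durrett's survey [5] asks for a proof that coexistence always occurs, and offers partial credit for a proof covering some parameters. We know of no published solution of either form.

The difficulty appears in the mean-field equation
$$u_i'=u_i(\beta_iu_{i-1}-\beta_{i+1}u_{i+1}).\tag{1.1}$$
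It conserves $H(u)=\sum_i\beta_{i-1}\log u_i$, so its interior orbits are closed. The general coexistence theorems for rapid stirring [4] and weak selection [6] need a repelling boundary, which (1.1) does not have. Our results require no condition on the rates.

**Theorem 1** ($d\le2$). *Let $\beta_0,\beta_1,\beta_2>0$. Assume that each type initially occupies at least a quarter of the neighborhood of the origin. Then the probability that all three types survive forever tends to one as $L\to\infty$, uniformly over such initial configurations.*

**Theorem 2** ($d\le2$). *Let $\beta_0,\beta_1,\beta_2>0$. Then, for all $L$ sufficiently large, coexistence occurs, and the stationary distribution can be chosen translation invariant.*

This answers Durrett's question, for all rates, in the long-range regime. The required range depends on the rates. We prove nothing about nearest neighbor interactions or about $d\ge3$.

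The plan of the proof has a parallel in Lanchier's two-scale multitype contact process [11]. There, a colony that is doomed in a finite patch lives long enough to invade adjacent patches, which is called the rescue effect, and the process is followed on two time scales. Here a colony is a region in which $H$ is bounded below. Carrying out this plan takes three steps.

1. *Entropy.* For widely different rates, spatial averages of $H$ need not increase. We show that they do, up to boundary terms, unless the three types meet at densities of order one.
2. *Rescue.* A meeting is therefore an obstruction, but it is also a new colony. It acts as a pacemaker for its surroundings and creates a large patch in which $H$ is bounded below. If a second meeting interferes, it is closer to the target and we restart from it.
3. *Repair.* Each invasion of an adjacent patch lowers $H$ slightly. The loss is recovered on a slower time scale, because noise desynchronizes orbits with different periods.

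The mechanism in the third step was identified heuristically, for two predator–prey patches, by Abta, Schiffer and Shnerb [1]. The weighted logarithmic estimate is in the tradition of Nash [12], and the lifting of types to integers is familiar from cyclic cellular automata [9]. Letting unwanted activity count as success recalls the epidemic argument of Durrett and Neuhauser [8].

## 2. The cyclic particle system in finite volume

We normalize time so that $\beta_0+\beta_1+\beta_2=1$ and rescale space so that the process lives on $L^{-1}\mathbb Z^d$. We let $N=L^d$ and write
$$\int u=N^{-1}\sum_xu(x),\qquad \langle u,u'\rangle=\int uu'.$$
The ball $B(x,r)$ is taken in the supremum norm $|\cdot|$, and $k$ is the uniform probability density on $B(0,1)$. We tile the lattice with *cubes* having $\lfloor L/2\rfloor$ sites per side, so that sites in equal or adjacent cubes are within distance one.

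The constants $c,C$ depend only on the rates and on parameters already fixed, and other dependencies appear as subscripts. The parameter $N$ is chosen last and is always assumed large.

We identify type $i$ with the vertex $\mathbf 1_i$ of the simplex $\Sigma\subset\mathbb R^3$, so that $f=k*\xi$. Let $V$ be the plane of vectors with zero sum, and define the bilinear map
$$(A(f)p)_i=\beta_if_ip_{i-1}-\beta_{i+1}f_{i+1}p_i.$$
Then $d\xi=A(f)\xi\,dt+dM$. The martingales $M(x)$ take values in $V$, have bounded jumps occurring at bounded rates, and never jump simultaneously.

Fix a small $\delta>0$ and a smooth $g:\Sigma\to[0,1]$ with $g(f)=0$ when $\min f_i\ge\delta$ and $g(f)=1$ when $\min f_i\le\delta/2$. Define a field $p(x,t)\in\Sigma$ by
$$\partial_tp=A(f)p+g(f)(\xi-p),\qquad p(\cdot,0)=\xi_0.$$
We put $e=\xi-p$ and $\bar e=k*e$, so that $f=k*p+\bar e$. The *mass* of type $i$ in a set is the integral of $p_i$ over that set, and $H(x,t)$ stands for $H(p(x,t))$. A space-time set is *regular* if all the $p_i$ and $f_i$ are at least $\delta$ on it. On such a set $\partial_tp=A(f)p$.

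For $I\subset\{1,\dots,d\}$, let $\partial_I$ be the product of the difference quotients in the directions of $I$. Let
$$\|u\|_x^2=\sum_I\int_{B(x,2)}|\partial_Iu|^2,$$
using only differences inside the ball. Since $\partial_Ik$ is bounded in $L^1$, we have $|\partial_If|\le C$ and $\|k*u\|_x^2\le C\int_{B(x,3)}|u|^2$. Finally, let $\sigma=\lceil\log^2N\rceil$, and let $\mathcal F_t$ be the natural filtration, with $\mathcal F_t=\mathcal F_0$ for $t<0$.

**Lemma 2.1.** *There are variables $Z(x,t)\ge1$ with the following properties. For $t\in[n,n+1)$, $Z(x,t)=Z(x,n)$ is determined by the process in $B(x,3)\times[n-\sigma,n+1]$, and $E(Z(x,n)^m\mid\mathcal F_{n-\sigma})\le C_{\delta,m}$ for all $m$. Simultaneously for all functions $u$,*
$$\Big|\int k(x-y)u(y)e(y)\,dy\Big|\le\frac{Z\,\|u\|_x}{\sqrt N},\qquad\Big|\int k(x-y)\,\bar e(y)\otimes e(y)\,dy\Big|\le\frac{Z^2}N .$$

*Proof.* We have $de=(A(f)-g(f))e\,dt+dM$. Let $\Phi(s,t)$ be the propagator of $A(f)-g(f)$ on $V$ at a given site.

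A vector of $V$ has a coordinate $j$ whose sign is opposite to that of the other two, and its $\ell^1$ norm is twice the modulus of this coordinate. Under $A(f)$ this modulus decays at rate at least $\beta_{j+1}f_{j+1}$. By the choice of $g$, it follows that $\Phi$ decays exponentially. Duhamel's formula then bounds $\partial_I\Phi$ and $\partial_I\partial_s\Phi$ by $C_\delta e^{-c_\delta(t-s)}$.

Write $M_{s,t}=M_t-M_s$. Integration by parts gives
$$e_t=\int_{n-\sigma}^t\partial_s\Phi(s,t)\,M_{s,t}\,ds+O(N^{-10}).$$
When $n<\sigma$, the integral starts at 0 and there is a term $\Phi(0,t)M_{0,t}$, which is treated like the integrand.

The norm $\|\cdot\|_x$ has an orthonormal basis $(\psi_j)$ of products of discrete cosines with $\sum_j\|\psi_j\|_\infty^2\le C$. With suprema over $t\in[n,n+1]$, $t\ge s,s'$, let
$$X_s^2=\sum_j\sup_t\Big|\int k(x-y)\psi_j(y)M_{s,t}(y)\,dy\Big|^2,$$
$$X_{s,s'}^2=\sum_{j,j'}\sup_t\Big|\iint k(x-y)k(y-z)\psi_j(y)\psi_{j'}(z)\,M_{s',t}(z)\otimes M_{s,t}(y)\,dy\,dz\Big|^2.$$
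By the Burkholder–Davis–Gundy inequality, the conditional $L^m$ norm of $X_s$ is at most $C_m(n+2-s)/\sqrt N$.

By Itô's product formula, each double integral is the sum of three terms. Two are martingales whose integrands are single integrals of the preceding kind. The third is $N^{-2}$ times a sum of $O(N)$ quadratic variations. So the conditional $L^m$ norm of $X_{s,s'}$ is at most $C_m(n+2-s\wedge s')^2/N$.

Expanding $u\,\partial_s\Phi$ and $\partial_s\Phi$ in the basis and applying Cauchy–Schwarz, we see that
$$Z^2=C_\delta\Big[1+N\Big(\int e^{-c_\delta(n-s)}X_s\,ds\Big)^2+N\iint e^{-c_\delta(2n-s-s')}X_{s,s'}\,ds\,ds'\Big]$$
has the required properties. $\square$

For an integer $r$, let $\varphi_r$ be the density of the sum of three independent uniform points of $[-r,r]^d$. It is supported in $B(0,3r)$, has lattice integral one, and is at least $cr^{-d}$ on $B(0,2r)$. Its square root is $Cr^{-d/2-1}$-Lipschitz. For every integer $m$, $\varphi_{mr}$ is an average of translates of $\varphi_r$.

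We call the noise *typical* at $(x,n)$ if the following two conditions hold for all $s\in[n,n+1]$ and $t\in[s,s+N]$, together with a condition (T3) stated in Section 6.

- **(T1)** $Z(x,s)\le N^{1/200}$ and $\int_s^tZ(x,\cdot)^2\le C_\delta(t-s)+N^{2/3}$.
- **(T2)** For all integers $r\le N^{0.6}$ with $t-s\le r\sqrt N$,
$$\Big|\int_s^t\big\langle\varphi_r(\cdot-x)\,1_{\rm regular}\nabla H(p),\,k*dM\big\rangle\Big|\le N^{-0.21}.$$

Given $\mathcal F_{n-\sigma}$, these conditions fail with probability smaller than any power of $N$. For (T1), use Lemma 2.1 and Azuma's inequality along residue classes modulo $\sigma+1$. For (T2), use Freedman's inequality: the jumps are at most $C_\delta/N$ and the predictable quadratic variation is at most $C_\delta N^{-1/2}$.

Until Section 7, the noise is assumed typical at all the points considered. In particular $|\bar e|^2\le N^{-0.99}$.

**Lemma 2.2.** *Fix $r$ and $m\in(0,1)$. If each type has mass at least $m$ in $B(x,r)$ at time $t$, then $p_i\ge(m/2)^{C_r}e^{-2(s-t)}$ on $B(x,r)$ for all $i$ and $s\ge t+1$.*

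*Proof.* We have $\partial_tp_i\ge\beta_if_ip_{i-1}-2p_i$. So masses decay at most exponentially, and type $i$ spreads from a cube to any equal or adjacent cube carrying type $i-1$. Each such move at worst squares the lower bound on the masses, up to a constant.

Take a walk through equal or adjacent cubes, label each step by a type carried by its cube, and do so in such a way that all three labels appear. The walk contains a stretch labeled $j$ that is flanked by the labels $j-1$ and $j+1$. Type $j+1$ travels along this stretch, which produces a cube carrying all three types. In two further moves every site of an adjacent cube receives all three types. The total number of moves is bounded in terms of $r$. $\square$

## 3. Entropy production away from meeting points

Let $\gamma_i=\beta_{i-1}\beta_i$. For $p,q$ in the interior of $\Sigma$, put $\Delta=q-p$ and
$$\Psi(p,q)=\nabla H(p)\cdot A(q)p=\sum_i\gamma_i\Big(\frac{p_{i-1}\Delta_i}{p_i}-\Delta_{i-1}\Big),\qquad\Theta_i=\Delta_i\Big(\frac{p_{i-1}}{p_i}-\frac{q_{i-1}}{q_i}\Big).$$
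Then $\Psi(p,q)+\Psi(q,p)=\sum_i\gamma_i\Theta_i$. We let $\Theta=\sum_i|\Theta_i|$.

**Lemma 3.1.** *We have*
$$|\Delta|^2\le C\Theta,\qquad p_{i-1}^2\Delta_i^2\le Cp_i(p_i+q_i)\Theta,\tag{3.1}$$
$$p_{i-1}\Delta_i/p_i\ge-C(\sqrt\Theta\wedge1),\qquad\Psi(p,q)+\Psi(q,p)\ge c\,\Theta-C|\Delta|^2.\tag{3.2}$$

*Proof.* Each $\Theta_i$ is symmetric in $(p,q)$. After exchanging $p$ and $q$ and rotating the labels, we may assume that $\Delta_0,\Delta_1\ge0\ge\Delta_2$. Then
$$\Theta_0\ge\max\Big(\Delta_0^2,\frac{p_2\Delta_0^2}{p_0q_0}\Big),\qquad\Theta_2\ge\frac{(\Delta_0+\Delta_1)\Delta_1}{p_2},\qquad\Theta_1\ge-\min\Big(\frac{\Delta_0\Delta_1}{p_1},\frac{\Delta_0^2}{q_0}\Big).$$
The last bound uses $\Theta_1\ge-(\sqrt{q_0}-\sqrt{p_0})^2$. These inequalities give $|\Delta|^2\le C\Theta$.

They also show that the negative part of $\Theta_1$ is at most each of $(p_0/p_2)\Theta_0$, $(p_2/p_1)\Theta_2$ and $\Delta_0^2/p_0$. For small $\epsilon$, one of the two ratios is less than $\epsilon$, or else $p_0\ge\epsilon^2/3$. This proves the second inequality in (3.2).

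Finally, $X=p_{i-1}|\Delta_i|/p_i$ satisfies $X^2\le(q_i/p_i)|\Theta_i|+X|\Delta|$. This gives the two remaining inequalities, since $X\le1$ when $\Delta_i<0$. $\square$

The term $-C|\Delta|^2$ in (3.2) is the obstacle to treating arbitrary rates. To control it, we define
$$G(x)=\int_{B(x,3)}|p(y)-p(x)|^2dy,\qquad D(x)=\int k(x-y)\Theta(p(x),p(y))\,dy,\qquad\bar D(x)=\int_{B(x,5)}D.$$
Fix $|h|\le1/2$ and let $w=p(\cdot+h)-p$. Averaging over common neighbors gives $|w(z)|^2\le C(D(z)+D(z+h))$.

Suppose that, on a cube $Q$, the average of $p_{i-1}$ is at least $7/8$, and let $U$ be the average of $p_i$. At least a quarter of the sites of $Q$ have $p_{i-1}\ge1/2$ and $p_i\le2U$. Averaging (3.1) over these sites, we find a number $U'$ such that
$$|p_i(z)-U'|^2\le CU(U+p_i(z))D(z)\quad\text{for all }z\text{ in }Q\text{ or an adjacent cube.}\tag{3.3}$$

**Definition 3.2.** Fix a small $a$, a large $K$ and a small $\lambda$. The point $(x,t)$ is a *meeting point* if each type has mass at least $\lambda$ in $B(x,K^2)$ at time $t$. It is *pure of type $i$* if $\int_{B(x,4)}(1-p_i)\le a$, and *mixed* if it is not pure of any type.

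**Lemma 3.3.** *Given $a$ small and $\epsilon>0$, one can choose $K$ and $\lambda$ so that the following holds, with $C_a$ independent of $\epsilon$. Assume that $B(x,K^2)\times[t-2K,t]$ is regular and that $(x,t)$ is not a meeting point. Label the types so that type 2 has mass less than $\lambda$ in $B(x,K^2)$ at time $t$.*

(a) *If type 1 has mass at least $a/2$ in $B(x,4)$ at a time $s\in[t-2K,t]$, then $x$ is pure of type 1 during $[s+C_a,t]$.*

(b) *If $x$ is the corner of a cube and $(x,t)$ is mixed, then*
$$\int_{B(x,4)}|w_t|^2\le\epsilon\bar D(x,t)+\int_{t-2K}^t\Big(\sum_y\omega(y-x)\bar D(y,s)+C_K\int_{B(x,K^2)}|\bar e|^2\Big)ds.$$
*Here $y$ runs over the corners of the cubes, and $\omega\ge0$ is a deterministic kernel with support in $B(0,K^2/2)$ and $\sum\omega\le\epsilon$.*

*Proof.* Throughout the time interval, the mass of type 2 is at most $\lambda e^{4K}$. Let $\beta=\beta_1$ and $P_s=\exp(s\beta\,k*)$, a convolution with a measure of mass $e^{\beta s}$. Consider the monotone equation
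$$\partial_tu=\beta(1-u)\,k*u.\tag{3.4}$$
Start it from $p_1$ at any time in $[t-2K,t]$. By Gronwall's lemma, on any fixed ball around $x$, $u-p_1$ is arbitrarily small in $L^1$ if $K$ is large and $\lambda=\lambda(K)$ is small. This remains true if the initial data are set to zero outside $B(x,4RK)$, for $R$ a large constant.

A solution of (3.4) with mass $a/4$ in $B(x,4)$ is at least $c_a$ on $B(x,5)$ one unit of time later. It then tends to 1 exponentially fast on $B(x,4)$. This proves (a).

For (b), let $U_Q(s)$ be the average of $p_1$ on the cube $Q$ at time $t-s$. There are constants $m,R$, depending only on $a$, such that for all $s\le2K$, over the cubes in $B(x,R(s+1))$,
$$\min_QU_Q(s)\le me^{-\beta s},\qquad\max_QU_Q(s)\ge e^{-\beta s}/m.\tag{3.5}$$
If the first inequality failed, comparison with a spatially constant solution of (3.4) would make $(x,t)$ pure of type 1. If the second failed, the bound $u_s\le P_su_0$ would make it pure of type 0. In both comparisons, $R$ is chosen so that the tail of $P_s$ is negligible.

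We now choose $K_1$ large, then $\eta$ small, then $K$ large, and distinguish two cases.

*Case 1: $\int_{B(x,5RK)}D(\cdot,t-s)>\eta K^d$ for all $s\in[K,2K]$.* The left-hand side of (b) is bounded by a constant. So (b) holds with a uniform kernel of total mass $C/(\eta K)$.

*Case 2: this integral is at most $\eta K^d$ for some $s\in[K,2K]$.* We first show that
$$e^{-\beta s'}/2m\le U_Q(s')\le2me^{-\beta s'}\qquad\text{for all }s'\le2K_1\text{ and }Q\subset B(x,4RK_1).\tag{3.6}$$

For adjacent cubes with $U_Q\le U_{Q'}\wedge\frac1{10}$, inequality (3.3) gives $(U_{Q'}-U_Q)^2\le CU_QU_{Q'}\bar D$. So the fourth powers of the increments of $\log(U_Q(s)\wedge\frac1{10})$ are at most $C\bar D$. By Morrey's inequality and (3.5),
$$U_Q(s)\le Ee^{-\beta s}\quad\text{on }B(x,4RK),\qquad E=m\exp(C_a\eta^{1/4}K).$$

Start (3.4) at time $t-s$ from the truncated data $u_0$. Let $\|\cdot\|$ be the largest $L^1$ norm on a unit ball. By Duhamel's formula,
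$$\|u_{K/2}-P_{K/2}u_0\|\le C\big(Ee^{-\beta(s-K/2)}\big)^2.$$

For $|h'|\le1/2$, the kernel $k$ dominates a multiple of a measure of the form $\mu*(\delta_0+\delta_{h'})$. So the random walk associated with $P_{K/2}$ contains a summand $h'\,\mathrm{Bin}(n,1/2)$, where $n$ is Poisson with mean of order $K$. Consecutive binomial probabilities are within a factor $1+\kappa$ of each other at distance at most $c\kappa n$ from $n/2$. Hence $z=u(\cdot+h')-(1+\kappa)u$ satisfies, at time $K/2$,
$$\|z_+\|\le CEe^{-\beta(s-K/2)}\big(e^{-c\kappa^2K}+Ee^{-\beta K/2}\big).$$

Where $z>0$ we have $u(\cdot+h')>u$, so (3.4) gives $\partial_tz_+\le\beta\,k*z_+$. Therefore, up to time $t$,
$$\|z_+\|\le CE\big(e^{-c\kappa^2K}+Ee^{-\beta K/2}\big).$$
Choose $\kappa$ with $(1+\kappa)^{100RK_1}\le3/2$, and then $\eta$ so small that this bound vanishes as $K\to\infty$. Chaining across cubes and using (3.5) proves (3.6).

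By (3.6), each cube in that ball contains, at each of those times, a set of measure $c_{K_1}$ on which $p_1\ge c_{K_1}$ and $p_2$ is arbitrarily small. So (3.1) gives
$$|w_2(z)|^2\le\epsilon'(D(z)+D(z+h)),$$
where $\epsilon'\to0$ as $\lambda\to0$. Since $w_0=-w_1-w_2$, the equation for $p_1$ gives
$$\partial_t|w_1|\le\beta\,k*|w_1|+C\big(|w_2|+k*|w_2|+|\bar e|+|\bar e(\cdot+h)|\big).$$

Apply Duhamel's formula inside $B(x,3RK_1)$, starting at a time $t-s'$ with $s'\in[K_1,2K_1]$.

- The forcing terms contribute an arbitrarily small multiple of $\bar D$, and the term in $\bar e$.
- The boundary terms involve $k*|w_1|\le C\sqrt{\bar D}$ with weight at most $e^{-K_1}$.
- For the initial term, (3.3) and (3.6) give $\int_Q|w_1|\le Cme^{-\beta s'}\sqrt{\bar D}$, and we also have $\int_Qw_1^2\le C\bar D$.

Now $P_{s'}$ is the identity plus $k$ convolved with a measure of mass at most $e^{\beta s'}$. By Jensen's inequality, the initial term therefore contributes at most $Cm^2$ times an average of $\bar D(\cdot,t-s')$. This average is a Poisson$(\beta s')$ mixture of kernels that do not depend on $s'$.

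The suprema of the Poisson weights over $s'\in[K_1,2K_1]$ sum to $O(\sqrt{K_1})$. Averaging over $s'$ thus gives a kernel of mass $Cm^2/\sqrt{K_1}$, which proves (b). $\square$

**Proposition 3.4.** *For suitable $a,K,\lambda$, the following holds with constants $c,C,C_1$ independent of $\delta$. Let $r\ge2K^2$ and $\varphi=\varphi_r(\cdot-x)$. Assume that $B(x,4r)\times[s,t]$ is regular and contains no meeting point.*

(a) *If $r\le N^{0.6}$ and $t-s\le N\wedge r\sqrt N$, then*
$$\langle\varphi,H_t\rangle\ge\langle\varphi,H_s-C_1G_s\rangle+\int_s^t\Big(c\langle\varphi,G\rangle-\frac{C_\delta}N\langle\varphi,Z^2\rangle\Big)-\frac{C(t-s+1)}{r^2}-N^{-1/5}.$$

(b) *Let $r$ and $t-s$ be bounded independently of $N$. Let $s\le t_1(\cdot)\le t_2(\cdot)\le t$ vary by at most $C_a$ over distance one. Then*
$$\langle\varphi,H(\cdot,t_2)\rangle\ge\langle\varphi,H(\cdot,t_1)\rangle+c\Big\langle\varphi,\int_{t_1}^{t_2}D\wedge1\Big\rangle-C-\frac{C\max(t_2-t_1)}{r^2}.$$

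*Proof.* Define
$$\bar\Psi(y)=\int k(y-z)\Psi(p(y),p(z))\,dz,\qquad D_\varphi=\iint k(y-z)(\varphi(y)\wedge\varphi(z))\,\Theta(p(y),p(z))\,dy\,dz.$$
By Lemma 3.1, $\Psi\ge-C(\sqrt\Theta\wedge1)$. Pair $(y,z)$ with $(z,y)$, and use (3.2) and the Lipschitz bound on $\sqrt\varphi$. This gives
$$\langle\varphi,\bar\Psi\rangle\ge cD_\varphi-C\langle\varphi,G\rangle-Cr^{-2},\qquad\langle\varphi,G+D\wedge1\rangle\le CD_\varphi+Cr^{-2}.\tag{3.7}$$
We show that the term $-C\langle\varphi,G\rangle$ can be absorbed after integration in time.

We have
$$\partial_tw=A(f)w+A(k*w)\,p(\cdot+h)+O(|\bar e|+|\bar e(\cdot+h)|).$$
Let $Q$ be a cube whose corner $y$ is pure of type $i-1$, and let $Y_Q=\int_Q|w|^2$. Replace $f$ and $p(\cdot+h)$ by $\mathbf 1_{i-1}$. This changes $Y_Q'$ by at most $Ca\bar D(y)$, apart from terms in $\bar e$. Moreover,
$$w\cdot A(\mathbf 1_{i-1})w\le-c|w|^2+Cw_i^2,\qquad|A(k*w)\mathbf 1_{i-1}|\le C|k*w_i|,$$
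and $\int_{B(y,2)}w_i^2\le Ca\bar D(y)$ by (3.3). Consequently, for every cube,
$$Y_Q'+cY_Q\le Ca\bar D(y)+C\int_{B(y,4)}|\bar e|^2+C\,1_{\rm mixed}\int_{B(y,4)}|w|^2,$$
with constants that depend only on the rates.

Multiply by $\varphi(y)$, integrate over $[s+2K,t]$, and sum over the cubes with $\varphi(y)\ge C_Kr^{-d-2}$. For these cubes, $\varphi$ varies by at most a factor 2 on $B(y,K^2)$. The other cubes contribute $O(r^{-2})$ to $\langle\varphi,|w|^2\rangle$.

We bound the mixed term by Lemma 3.3(b). By Lemma 3.3(a), applied at the last mixed time, a site is mixed for at most $C_a$ units of time in any interval of length $2K$. So each value of $\bar D$ is used with total weight at most $C(1+C_a)\epsilon$.

Gronwall's lemma handles the interval $[s,s+2K]$, and chaining bounds $G$ in terms of differences $w$. We obtain
$$\int_s^t\langle\varphi,G\rangle\le C\big(a+(1+C_a)\epsilon\big)\int_s^tD_\varphi+C_K\Big(\langle\varphi,G_s\rangle+\frac{t-s+1}{r^2}+\int_s^t\langle\varphi,|\bar e|^2\rangle\Big).\tag{3.8}$$
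We fix $a$ small and then $\epsilon$ small, so that the first term on the right is absorbed in (3.7).

For (b), we have $\partial_tH=\bar\Psi+O(|\bar e|/\delta)$. The preceding argument applies between the two surfaces, except in layers of bounded thickness along them. In these layers we use $\Psi\ge-C$ and $G\le C$.

For (a), the term linear in $\bar e$ must be removed. Differentiating the identity $\nabla H(p)\cdot A(p)p=0$ in the direction $\bar e$, we find
$$d\big[H(p)+\nabla H(p)\cdot\bar e\big]=(\bar\Psi+\rho)\,dt+\nabla H(p)\cdot k*dM,$$
where
$$\rho(y)=\bar e\cdot\nabla^2H(p)\,A(f-p)p+\nabla H(p(y))\cdot\int k(y-z)A(f(z)-p(y))\,e(z)\,dz.$$
Write $f(z)-p(y)=k*(p-p(y))(z)+\bar e(z)$. Lemma 2.1 then gives
$$|\rho|\le C_\delta\big(Z\sqrt{G/N}+Z^2/N\big).$$
Part (a) follows from (3.7), (3.8), Young's inequality and (T2). $\square$

## 4. The rescue effect

In this section we show that a bounded colony creates a large one. All space-time regions are bounded independently of $N$, so $\bar e$ is negligible. Consider a convex region that contains no meeting point and has a regular neighborhood.

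Suppose that $x$ is mixed at time $s$. Apply Lemma 3.3(a) at time $s+K$, and call the rare type $n+1$. Then $x$ is pure of type $n-1$ during $[s-K,s-C_a]$ and pure of type $n$ during $[s+C_a,s+K]$. So the history of $x$ consists of long pure periods of successive types, separated by transitions of bounded duration.

The field $k*p$ is Lipschitz and stays near the boundary of $\Sigma$. Its angle around the center of $\Sigma$ therefore has a continuous lift on the region. We normalize the lift so that vertices correspond to integers, and let $t_n(x)$ be the first time it equals $n-1/2$ at $x$.

**Lemma 4.1.** *For $|x-y|\le1$ we have $|t_n(x)-t_n(y)|\le C_a$. From the third transition on, at every site,*
$$1\le t_{n+1}-t_n\le C(t_n-t_{n-1}),\qquad-H(\cdot,t_n)\le\gamma_n(t_n-t_{n-1})+C,\tag{4.1}$$
$$0.99\,\gamma_{n+1}(t_{n+1}-t_n)\le-H(\cdot,t_n)+C+C\int_{t_n}^{t_{n+1}}D\wedge1.\tag{4.2}$$

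*Proof.* At time $t_n(x)$, type $n$ has mass at least $c$ in $B(x,1)$. By Lemma 3.3(a) it takes over $B(x,4)$ within time $C_a$, which gives the first claim.

While $x$ is pure of type $n$, the mass $\mu$ of type $n+1$ in $B(x,3)$ satisfies $\mu'\ge c\mu$. So the period lasts at most $C(1+|\log\mu|)$, where $\mu$ is the initial mass. This mass is at least $ce^{-(t_n-t_{n-1})}$, which proves the first part of (4.1).

The same inequality shows that the integral of $f_{n+1}(x)$ over the pure period is $O(a)$, with a constant independent of $a$. Also, $p_{n-1}(x)$ falls to $O(a)$ within bounded time. It remains $O(a)$ through the next transition and the next pure period. Hence, after one complete period,
$$p_n(x)\ge1-O(a)\quad\text{on }[t_n+C,t_{n+1}-C],\qquad p_{n-1}(x),\,p_n(x)\ge c\quad\text{at time }t_n.$$
It follows that $p_{n-2}(x,t_n)\ge c\exp(-\beta_{n-1}(t_n-t_{n-1}))$, which gives the second part of (4.1).

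Finally, by (3.2), on $[t_n+C,t_{n+1}-C]$,
$$\partial_t\log p_{n+1}\ge\beta_{n+1}-O(a)-C\sqrt{D\wedge1}.$$
Use $\sqrt{D\wedge1}\le a+(D\wedge1)/a$, integrate, and multiply by $\beta_n$. Since $a$ was chosen small, (4.2) follows. $\square$

We say that $(x,n)$ is *$(r,v)$-fast* if $t_{n+3r}(x)-t_n(x)\le rv$. In words, the next $r$ cycles last at most $v$ on average.

**Lemma 4.2.** *Let $r$ and $v$ exceed a suitable constant, and let $(x,n)$ be $(r,v)$-fast.*

(a) *If $|y-x|\le20r$, then $(y,n)$ is $(r,1.01v)$-fast.*

(b) *If the region contains $B(x,4r)\times[t_{n-2}(x)-Cr,\ t_n(x)+Cvr^{1.9}]$, then $(x,m)$ is $(r,1.02v)$-fast for all $n+3r\le m\le n+r^{1.9}$.*

*Proof.* Part (a) follows from the Lipschitz bound. For (b), let $\varphi=\varphi_r(\cdot-x)$ and $\Gamma=\sum_i1/\gamma_i$. We have $\langle\varphi,t_{n+3r}-t_n\rangle\le r(v+C)$. So there is $m_0\in(n,n+3r]$ with
$$\gamma_{m_0}\langle\varphi,t_{m_0}-t_{m_0-1}\rangle\le(v+C)/\Gamma.$$
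Let $E_m=\langle\varphi,t_m-t_{m_0-1}\rangle$. As long as $E_m\le vr^{1.95}$, inequality (4.1) and Proposition 3.4(b) give
$$\langle\varphi,-H(\cdot,t_m)\rangle+c\Big\langle\varphi,\int_{t_{m_0}}^{t_m}D\wedge1\Big\rangle\le v/\Gamma+C+Cvr^{-0.05}.\tag{4.3}$$
Summing (4.2) then gives $E_m\le Cv(m-m_0+1)$. Since $E_{m+1}\le CE_m$ by (4.1), induction shows that (4.3) holds for all $m\le n+2r^{1.9}$.

Summing (4.2) over $3r$ consecutive indices now yields
$$0.99\,\langle\varphi,t_{m+3r}-t_m\rangle\le rv+C(r+v+vr^{0.95}).$$
The Lipschitz bound transfers this to $x$, which proves (b). $\square$

**Proposition 4.3.** *Let $r$ be large, $1\le v\le\log r$, and $\delta$ small depending on $r$. Let $\nu$ be a unit vector and $\mathbb H=\{y:(y-x)\cdot\nu\ge0\}$. Assume that each type has mass at least $e^{-v}$ in $B(x,1)$ at time $t$, and that $(\mathbb H\cap B(x,20r))\times[t,t+r^2]$ contains no meeting point. Then*
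$$H\ge-Cv(\log r)^{1/4}\quad\text{on }(\mathbb H\cap B(x,r))\times[t+r^{3/2},t+r^{7/4}].$$

*Proof.* By Lemma 2.2, the region has a regular neighborhood from time $t+1$ on. Choose integers $q_0<\dots<q_I=r$ with $q_j=\lceil q_{j+1}^{2/3}\rceil$ and $q_0$ between two large constants. Then $(3/2)^I\le C\log r$.

Let $x_j=x+10q_j\nu$, rounded to the lattice, so that $B(x_j,4q_j)\subset\mathbb H$. By Lemma 2.2 and the bound on the length of a pure period, $(x_0,n_0)$ is $(q_0,Cv)$-fast for an index $n_0$ reached within time $Cv$. We take $n_0$ late enough for Lemma 4.2(b) to apply.

*Going up.* Suppose that $(x_j,n_j)$ is $(q_j,v_j)$-fast, and let $n_{j+1}=n_j+\lceil q_j^{1.8}\rceil$. Cover $q_{j+1}$ cycles by blocks of $q_j$ cycles and apply both parts of Lemma 4.2. This shows that $(x_{j+1},n_{j+1})$ is $(q_{j+1},1.05v_j)$-fast. At the top scale, $(x_I,m)$ is $(r,1.02v_I)$-fast for every $m$ between $n_0+Cr^{1.2}$ and $n_0+r^{1.9}$.

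*Going down.* Fix $y\in\mathbb H\cap B(x,r)$ and let $y_j=y+10q_j\nu$. Suppose that all blocks of $q_{j+1}$ cycles in a range of indices are fast at $y_{j+1}$, or at $x_I$ when $j+1=I$. By Lemma 4.2(a), they are fast at $y_j$ too. Each of them contains a fast block of $q_j$ cycles. Since $q_j^{1.9}$ is much larger than $q_{j+1}$, Lemma 4.2(b) makes all blocks of $q_j$ cycles fast at $y_j$, after the first $6q_{j+1}$ indices. This step also costs a factor at most $1.05$.

At the bottom scale, every period at $y$ with index between $n_0+Cr^{1.2}$ and $n_0+r^{1.9}$ lasts at most
$$Cv\,(1.05)^{2I}\le Cv\,(3/2)^{I/4}\le Cv(\log r)^{1/4}.$$
These periods cover the time interval in the statement. We conclude by (4.1) and $\partial_tH\ge-C$. $\square$

The exponent $1/4$ matters. Constants that are exponential in $|H|$ are still smaller than any power of $r$.

## 5. Invasion of adjacent patches

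Let $r_0$ be a large integer and $\ell=(\log r_0)^{1/3}$. We write $C_*$ for any quantity bounded by $e^{C\ell}$, so that $C_*=r_0^{o(1)}$.

Let $\omega(h)$ be the inverse of the period of the orbit $\{H=h\}$ of (1.1). As $h\to-\infty$ the period is of order $|h|$. Indeed, the functions $\log u_i$ have bounded speed, and near each vertex the invading type grows exponentially. Hence $\omega'(h_0)\ge c\ell^{-2}$ for some $h_0\in[-C\ell,-\ell]$.

Let $\theta\in\mathbb R/\mathbb Z$ be the fraction of a period elapsed since the orbit crossed the ray from the equilibrium to the midpoint of a fixed edge. Near the level $h_0$ this crossing is uniformly transversal. By Gronwall's lemma, the derivatives of $\theta$ and $\omega$ up to order three are bounded by $C_*$ there. So there is $b=1/C_*$ such that $\omega'\ge c\ell^{-2}$ on $[h_0-3b,h_0+3b]$.

We call $[h_0-2b,h_0+2b]$ the *band*. Let $\chi$ be smooth and nondecreasing, equal to the identity on the band, constant on each side of $[h_0-3b,h_0+3b]$, and with derivatives up to order three bounded by $C_*$.

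**Lemma 5.1.** *Let $B$ be a ball of radius $r\ge1$ and $I$ a time interval of length at least $\sqrt r$, with $B\times I$ regular. Let $\bar G$ be the average of $G+|\bar e|^2$ over $B\times I$. Then the average of $|\chi(H(x,t))-\chi(H(y,t))|$ over $x,y\in B$ and $t\in I$ is at most $C_*(\sqrt{r\bar G}+r\bar G)$.*

*Proof.* Consider the one-form $\alpha=(\chi'/\omega')(H)\,d\theta$, extended by zero to $\Sigma$. Along (1.1) we have $\theta'=\omega(H)$, so the Lie derivative of $\alpha$ is $d\chi(H)$.

Write $\partial_tp=A(p)p+E$, where $|E|^2\le C\tilde G$ and $\tilde G=G+|\bar e|^2$. Join $x$ to $x+h$ inside $B$ by points $x_0,\dots,x_n$, with $n\le Cr$ and steps of length at most one. The offsets $x_i-x$ can be taken to depend only on $h$. Put
$$Y=\chi(H(x+h))-\chi(H(x)),\qquad S=\sum_i\alpha(p(x_i))\cdot(p(x_{i+1})-p(x_i)).$$
We have $|p(x_{i+1})-p(x_i)|^2\le C(G(x_i)+G(x_{i+1}))$. By Taylor's formula, the terms of $S'$ that are linear in $E$ telescope. With $\tilde G_i=\tilde G(x_i)$, we obtain
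$$|Y-S'|\le C_*\Big(\sqrt{\tilde G_0}+\sqrt{\tilde G_n}+\sum_i\tilde G_i\Big),\quad|S|\le C_*\sum_i\sqrt{\tilde G_i},\quad|Y'|\le C_*\Big(\sqrt{\tilde G_0}+\sqrt{\tilde G_n}\Big).$$
On an interval of length $\tau$, test the first inequality against a tent function and use the third to control the oscillation of $Y$. This gives
$$\int|Y|\le C_*\int\Big(\frac1\tau\sum_i\sqrt{\tilde G_i}+\tau\Big(\sqrt{\tilde G_0}+\sqrt{\tilde G_n}\Big)+\sum_i\tilde G_i\Big).$$
Partition $I$ into intervals of length of order $\sqrt r$ and average over $x$ and $h$. $\square$

We now define the scales
$$r_j=10^{4j}r_0,\qquad T_j=r_j^{7/4},\qquad\eta_j=r_j^{-1/10},\qquad m_j(x,t)=\langle\varphi_{r_j}(\cdot-x),H_t\rangle.$$
Let $J$ be the first index with $r_J\ge\sqrt N$. We fix $r_0$ so large that $10^9\sum_j\eta_j\le b/2$ and the inequalities below hold.

We then fix $\delta$ so small that Proposition 4.3 applies for $r\le r_0^3$, and that a ball on which $H\ge-\ell^2$ is regular once its radius is reduced by one.

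**Definition 5.2.** The point $(x,t)$ is *$(j,v)$-good* if

1. $H\ge-\ell^2$ on $B(x,50r_j)\times[t,t+4T_j]$, and
2. $m_j(x,s)\ge v$ for all $s\in[t,t+2T_j]$.

It is *$j$-free* if $B(x,100r_j+r_0^2)\times[t,t+10T_j+r_0^3]$ contains no meeting point.

**Proposition 5.3.** *Let $j\le J$ and let $(x,t)$ be $(j,v)$-good, with $v\in[h_0-b/2,h_0]$.*

(a) *If $(x,t)$ is $j$-free, then $(y,t+T_j)$ is $(j,v-\eta_j)$-good for all $|y-x|\le r_j$.*

(b) *If $j<J$ and $(x,t)$ is $(j+1)$-free, then $(x,t+T_{j+1})$ is $(j+1,v-10^8\eta_j)$-good.*

*Proof.* We prove (a) by induction on $j$, for all $v\in[h_0-b+10^8\sum_{i<j}\eta_i,\ h_0]$. Write $r=r_j$ and $T=T_j$, and let $\tilde m_j$ be defined like $m_j$ with $H-C_1G$ in place of $H$.

*Condition 2.* Proposition 3.4(a) and (T1) give, for $|y-x|\le10r$,
$$m_j(y,s')\ge\tilde m_j(y,s)-r^{-1/8},\qquad t\le s\le s'\le t+4T.\tag{5.1}$$
Applied to $\varphi_{10r}$, the same proposition shows that $G+|\bar e|^2$ has average at most $C_*/T$ on $B(x,4r)\times[t,t+T]$. By Lemma 5.1, there is a time $s\in[t,t+T/2]$ at which, on $B(x,4r)$,
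$$\operatorname{avg}G\le C_*r^{-7/4},\qquad\operatorname{avg}|\chi(H(z))-\chi(H(z'))|\le C_*r^{-3/8}.\tag{5.2}$$
Since $H\le0$ and $m_j(x,s)\ge v$, a fraction at least $r^{-1/8}/C_*$ of this ball has $H\ge v-r^{-1/8}$. By (5.2), the fraction with $H<v-2r^{-1/8}$ is then at most $C_*r^{-1/8}$. Since $H\ge-\ell^2$, we get $\tilde m_j(y,s)\ge v-C_*r^{-1/8}$ for $|y-x|\le r$. Condition 2 for $(y,t+T)$ follows from (5.1).

*Condition 1 when $j=0$.* Since $m_0(x,t)\ge v$, some unit ball within distance $4r_0$ of $x$ has mass at least $e^{-C\ell}$ of each type. Apply Proposition 4.3 with radius $\lceil r_0^{1.1}\rceil$ to two opposite half-spaces. This gives $H\ge-C\ell^{7/4}\ge-\ell^2$ on the required box.

*Condition 1 when $j\ge1$.* Since $\varphi_{r_j}$ is an average of translates of $\varphi_{r_{j-1}}$, there is $z\in B(x,3r)$ with $\tilde m_{j-1}(z,s)\ge v-\eta_j$. By (5.1) at scale $j-1$, the point $(z,s)$ is $(j-1,v-2\eta_{j-1})$-good.

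Now iterate (a) at scale $j-1$, at most $5\cdot10^7$ times, staying inside $B(x,55r)$. All the points used are $(j-1)$-free. Every point of this ball is reached within $6\cdot10^5$ steps, which take time less than $T/2$. So the resulting good points cover $B(y,50r)\times[t+T,t+5T]$. This completes the proof of (a).

For (b), iterate (a) in the same way starting from $(x,t)$, and use that $m_{j+1}$ is an average of values of $m_j$. $\square$

## 6. The slow time scale

The losses in Proposition 5.3 are summable over scales, but they accumulate when the invasion is repeated. Noise also lowers $H$, at rate at most $C_\delta/N$. We now show that noise forces $G$ to exceed any prescribed multiple of $1/N$.

**Lemma 6.1.** *For each $\Lambda$ there are constants $\tau,\Lambda'$ and variables $W(x,t)\in[0,\Lambda']$, determined by the process in $B(x,3\sigma)\times[t-2\sigma,t+\tau+1]$, such that $E(W(x,t)\mid\mathcal F_t)\ge\Lambda$. They have the following property. Let $S$ be the event that $B(x,2\sigma)\times[t,t+\tau]$ is regular and has $Z\le N^{1/200}$. On $S$, if $H(x,t)$ is in the band, then*
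$$W(x,t)\le C\big(NG+Z^2+k*Z^2\big)(x,t+\tau)+\Lambda'N^{0.8}Y,\tag{6.1}$$
*where $Y=\int_t^{t+\tau}\big(G(x,s)+\int_{B(x,2\sigma)}G(\cdot,s)\big)ds$ and $C$ does not depend on $\Lambda$.*

*Proof.* Set $W=\Lambda'$ if $H(x,t)$ is outside the band or $S$ fails. Assume now that $H(x,t)$ is in the band. Let $u$ solve (1.1) with $u(t)=p(x,t)$, and let $\zeta=f-u$. By bilinearity,
$$d\zeta=\big[A(u)\zeta+A(k*\zeta)u\big]ds+k*dM+\rho\,ds,\qquad\rho=k*\big(A(\zeta)(\xi-u)\big).$$
On $S$, Lemma 2.1 gives $|\rho(y)|\le C\int_{B(y,3)}|p-u|^2+CN^{-0.99}$ for $y\in B(x,\sigma)$. If moreover $Y\le N^{-0.8}$, chaining and Gronwall's lemma give
$$\int_t^{t+\tau}\sup_{B(x,\sigma)}|\rho|\le C_\tau\sigma^CN^{-0.8}.$$

The propagator of the linear part is a convolution with a matrix-valued measure. Its total variation is at most $C_\tau$, and its tail beyond distance $\sigma/2$ is $O(N^{-10})$. Hence, for $|y-x|\le1$,
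$$f(x,t+\tau)-f(y,t+\tau)=a_y+\mathcal N_y+o(N^{-1/2}),\qquad\mathcal N_y=\int_t^{t+\tau}\!\!\int_{B(x,\sigma)}b_{y,s}(z)\,dM_s(z)\,dz.$$
Here $a_y$ and the matrices $b_{y,s}$ are determined by the state in $B(x,2\sigma)$ at time $t$. Let
$$X=N\int k(x-y)|a_y+\mathcal N_y|^2dy,$$
and set $W=X\wedge\Lambda'$ on $S$. We have $|f(x)-f(y)|^2\le C(G(x)+|\bar e(x)|^2+|\bar e(y)|^2)$, which proves (6.1) when $Y\le N^{-0.8}$. When $Y>N^{-0.8}$, (6.1) is trivial.

It remains to bound the conditional mean. We may assume that $P(S\mid\mathcal F_t)\ge1/2$, since otherwise it suffices to take $\Lambda'\ge2\Lambda$.

The predictable quadratic variation of $\sqrt N\mathcal N_y$ is
$$\iint\sum_i\beta_if_i\,\xi_{i-1}\,|b_{y,s}(\mathbf 1_i-\mathbf 1_{i-1})|^2\,dz\,ds.$$
On $S$ we have $f_i\ge\delta$. The remaining coefficient of $\xi_{i-1}$ is bounded and of bounded variation in $z$. After smoothing it at scale $N^{-1/100}$, Lemma 2.1 lets us replace $\xi_{i-1}$ by $p_{i-1}\ge\delta$ with error $o(1)$. Plancherel's formula gives
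$$E(X\mid\mathcal F_t)\ge c_\delta\int\mu(q)\,\hat k(q)^2\int_t^{t+\tau}\|U_{\mu(q)}(s,t+\tau)\|^2\,ds\,dq-o(1).\tag{6.2}$$
Here $\mu(q)=1-\hat k(q)$, and $U_\mu$ is the propagator on $V$ of $\zeta\mapsto A(u)\zeta+(1-\mu)A(\zeta)u$.

Let $\mathcal M_\mu$ be this propagator over one period ending at time $t+\tau$. In the coordinates $(H,\theta)$, the matrix $\mathcal M_0$ is unipotent, with off-diagonal entry $\omega'/\omega\ne0$. Also $\mathcal M_\mu=\mathcal M_0+O(\mu)$.

So $\tilde{\mathcal M}=\mathcal M_\mu/\sqrt{\det\mathcal M_\mu}$ has trace $2\cos\vartheta$, where $\vartheta$ is real or imaginary and $|\vartheta|^2\le C\mu$. Its traceless part is bounded away from zero, and
$$\tilde{\mathcal M}^n=\cos(n\vartheta)\,\mathrm{Id}+\frac{\sin n\vartheta}{\sin\vartheta}\,(\tilde{\mathcal M}-\cos\vartheta\,\mathrm{Id}).$$
Since $(\det\mathcal M_\mu)^n\ge c$ for $n\le1/\mu$, we obtain, for small $\mu$,
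$$\sum_{n\le1/\mu}\|\mathcal M_\mu^n\|^2\ge c\min(\mu^{-3},\mu^{-1}|\vartheta|^{-2})\ge c\mu^{-2}.$$
Thus the time integral in (6.2) is at least $c\mu^{-2}$ when $C/\tau\le\mu\le c$, uniformly over the band. For small $q$, $\mu(q)$ is of order $|q|^2$, so
$$E(X\mid\mathcal F_t)\ge c_\delta\int_{C/\sqrt\tau\le|q|\le c}\frac{dq}{|q|^2}-o(1).$$
Because $d\le2$, this exceeds $2\Lambda$ for $\tau$ large.

Finally, the conditional fourth moment of $\sqrt N\mathcal N_y$ is at most $C_\tau$. If $N\int k(x-y)|a_y|^2dy$ exceeds a large constant, then $X\ge2\Lambda$ with probability at least $1/2$. Otherwise $X$ has a bounded second moment. In both cases $E(X\wedge\Lambda'\mid\mathcal F_t)\ge\Lambda$ for $\Lambda'$ large. $\square$

The constant $\Lambda$ is fixed in the next proof. We can now state the last condition defining typical noise.

- **(T3)** $\int_s^tW(x,\cdot)\ge\Lambda(t-s)-N^{2/3}$.

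By Azuma's inequality along residue classes modulo $\lceil\tau\rceil+2$, this condition also fails with conditional probability smaller than any power of $N$.

**Proposition 6.2.** *If $(x,t)$ is $J$-free and $(J,v)$-good, with $v\in[h_0-b/2,h_0]$, then $(x,t+T_J)$ is $(J,v+N^{-1/8})$-good.*

*Proof.* Condition 1 follows from Proposition 5.3(a). Write $r=r_J$, $T=T_J$ and $\varphi=\varphi_r(\cdot-x)$, and note that $r^2\ge N$ and $T\ge N^{7/8}$. As in the proof of Proposition 5.3, $G$ has average $O(1/T)$ on $B(x,4r)\times[t,t+T]$.

If $\tilde m_J(x,s)\ge h_0+b/2$ for some $s\in[t,t+T]$, condition 2 follows from (5.1). Otherwise $m_J(x,s)\in[h_0-b,h_0+b]$ for all but a fraction $o(1)$ of these times.

By Lemma 5.1, at most times $\chi(H)$ is within $o(1)$ of a constant on most of $B(x,4r)$. Since $H$ is bounded, the bound on $m_J$ forces this constant into the interior of the band. So $H$ is in the band on all but a fraction $o(1)$ of the box.

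Integrate (6.1) against $\varphi$ over $[t+T/2,t+T-\tau]$. The term in $Y$ contributes $O(\sigma^dN^{0.8})=o(T)$, and the points outside the band contribute $o(T)$. By (T1) and (T3),
$$\Lambda T/3\le CN\int_{t+T/2}^{t+T}\langle\varphi,G\rangle+C_\delta T.$$
Choose $s\in[t,t+T/2]$ with $\langle\varphi,G_s\rangle=O(1/T)$. For $s'\in[t+T,t+3T]$, Proposition 3.4(a) and (T1) give
$$m_J(x,s')\ge v+(c\Lambda-C_\delta)\,T/N-2N^{-1/5}.$$
The constants do not depend on $\Lambda$, so we can fix $\Lambda$ with $c\Lambda-C_\delta\ge2$. $\square$

## 7. Proof of Theorems 1 and 2

**Definition 7.1.** A space-time point is a *source* if it is a meeting point or is $(J,h_0)$-good.

The next lemma says that a source can be moved in any direction, whatever the surrounding configuration. In this section, distances are Euclidean.

**Lemma 7.2.** *Let $(x,t)$ be a source and $\nu$ a unit vector. There is a source $(x',t')$ within distance $C\sqrt N$ of $x$, with $t\le t'\le t+CN$, that has the following properties.*

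(a) *If $(x,t)$ is a meeting point, then $t'\ge t+1$ and $(x'-x)\cdot\nu\ge1$. Moreover, $(x'-x)\cdot\nu\ge300r_J$ unless $(x',t')$ is a meeting point.*

(b) *Otherwise, either $(x',t')$ is a meeting point within distance $150r_J$ of $x$, or $t'\ge t+1$ and $x'$ is within distance one of $x+r_J\nu$.*

*Proof.* For (a), we may assume that there is no meeting point $(x',t')$ with $(x'-x)\cdot\nu\ge1$ and $t'\ge t+1$ in the stated range.

Apply Lemma 2.2, and then Proposition 4.3 at $(x+2\nu,t+1)$ with radius $r_0^3$ and $v=C$. This gives $H\ge-C\ell^{3/4}\ge h_0$ on a large half-box. In particular, there is a $(0,h_0)$-good point at depth $r_0^3/2$ in the direction $\nu$.

At each scale $j<J$, use Proposition 5.3(a) to move a further $400r_{j+1}$ in the direction $\nu$, and then use Proposition 5.3(b) to pass to scale $j+1$. All the points used are free, because their neighborhoods lie in the half-space. The total loss is at most $b/2$.

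We reach a $(J,h_0-b/2)$-good point at depth at least $300r_J$. At most $N^{1/8}$ applications of Proposition 6.2, which take time at most $CN$, restore the level $h_0$.

For (b), we may assume that there is no meeting point within distance $150r_J$ during $[t,t+CN]$. Apply Proposition 5.3(a) once, and then Proposition 6.2 repeatedly. $\square$

Let $X=N^2$ and $Y=N^4$, and let $x_z=(3Xz,0,\dots,0)$. For $z+n$ even, call $(z,n)$

- *wet* if there is a source within distance $X$ of $x_z$ at a time in $[nY,nY+CN]$;
- *open* if the noise is typical throughout $B(x_z,10X)\times[nY,(n+2)Y]$.

**Proposition 7.3.** *If $(z,n)$ is wet and open, then $(z-1,n+1)$ and $(z+1,n+1)$ are wet. Moreover, there is $\epsilon_N\to0$ such that, for every initial configuration, any $m$ sites at mutual supremum distance more than 10 are all closed with probability at most $\epsilon_N^m$.*

*Proof.* Apply Lemma 7.2 repeatedly, with $\nu$ pointing toward $x_{z\pm1}$. Give a source a potential equal to its distance from this target, plus $200r_J$ if it is not a meeting point.

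While the distance exceeds $X/2$, each move lowers the potential by at least $1/2$. So the source comes within $X/2$ of the target in time $O(N^3)$. Continuing the same rule keeps it within distance $X$. Every two moves take at least one unit of time and each takes at most $CN$. This proves the first claim.

For the second, a closed site contains one of at most $N^{11}$ points $(x,t)$ at which the noise is atypical. Each of these events depends only on the process in $B(x,N)\times[t-N,t+N+1]$. Given $\mathcal F_{t-N}$, it has probability at most $N^{-100}$.

Choose one such point for each of the $m$ sites. Divide time into layers of length $3N$, and keep at least $m/2$ points whose layers have the same parity. Distinct retained layers involve disjoint time intervals. Two retained points in the same layer are at distance at least $X$.

Condition on the past up to $N$ units of time before a layer. Outside a local event of probability at most $e^{-N}$, the process near such a point is determined by the Poisson clocks within distance $N^{3/2}$ of it. So the events in one layer are contained in conditionally independent events of probability at most $2N^{-100}$. Successive conditioning and a union bound give
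$$N^{11m}(2N^{-100})^{m/2},$$
which proves the claim. $\square$

We use two standard facts about oriented percolation satisfying this product bound [3, Section 4]. As $\epsilon_N\to0$, the probability of an infinite open path from the origin tends to one. Also, for $\epsilon_N$ small, $(0,2n)$ is reached by an open path from level 0 with probability at least $1/2$, for all large $n$.

*Proof of Theorem 1.* Since $\lambda<1/4$ and $p(\cdot,0)=\xi_0$, the origin is a meeting point at time 0. With probability tending to one there is an infinite open path from the origin, and all its sites are wet. By Lemma 2.2 and (T1), all three types are present near a source at all times between one and two units later. A type that has disappeared never reappears, so all three survive. $\square$

*Proof of Theorem 2.* Start from the configuration in which the type of a site is its first unscaled coordinate modulo 3, shifted by a uniform random type. This law is translation invariant, and all sites of level 0 are wet.

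With probability at least $1/4$, the site $(0,2n)$ is both wet and open for large $n$, because $\epsilon_N$ is small. So, as in the previous proof, the probability that all three types occur in $B(0,2X)$ has Cesàro averages in time that are bounded away from zero.

The process is Feller. A subsequential limit $\pi$ of the Cesàro averages of its laws is therefore stationary and translation invariant. It gives positive probability to the event $E$ that all three types occur.

The complement of $E$ is absorbing, so by stationarity $E$ is invariant up to a null set. Hence $\pi(\cdot\mid E)$ is stationary and translation invariant. By the ergodic theorem, under this measure each type almost surely has a positive density. $\square$

## References

[1] Abta, R., Schiffer, M. and Shnerb, N. M. (2007). Amplitude-dependent frequency, desynchronization, and stabilization in noisy metapopulation dynamics. *Phys. Rev. Lett.* **98** 098104.

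[2] Bramson, M. and Griffeath, D. (1989). Flux and fixation in cyclic particle systems. *Ann. Probab.* **17** 26–45.

[3] Durrett, R. (1995). Ten lectures on particle systems. *Lecture Notes in Math.* **1608** 97–201. Springer, Berlin.

[4] Durrett, R. (2002). Mutual invadability implies coexistence in spatial models. *Mem. Amer. Math. Soc.* **156**.

[5] Durrett, R. (2009). Coexistence in stochastic spatial models. *Ann. Appl. Probab.* **19** 477–496.

[6] Durrett, R. (2014). Spatial evolutionary games with small selection coefficients. *Electron. J. Probab.* **19**, no. 121.

[7] Durrett, R. and Levin, S. (1998). Spatial aspects of interspecific competition. *Theor. Popul. Biol.* **53** 30–43.

[8] Durrett, R. and Neuhauser, C. (1991). Epidemics with recovery in $D=2$. *Ann. Appl. Probab.* **1** 189–206.

[9] Fisch, R., Gravner, J. and Griffeath, D. (1991). Cyclic cellular automata in two dimensions. In *Spatial Stochastic Processes*, 171–185. Birkhäuser, Boston.

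[10] Foxall, E. and Lyu, H. (2018). Clustering in the three and four color cyclic particle systems in one dimension. *J. Stat. Phys.* **171** 470–483.

[11] Lanchier, N. (2010). Two-scale multitype contact process: coexistence in spatially explicit metapopulations. arXiv:1003.0117.

[12] Nash, J. (1958). Continuity of solutions of parabolic and elliptic equations. *Amer. J. Math.* **80** 931–954.

[13] Silvertown, J., Holtier, S., Johnson, J. and Dale, P. (1992). Cellular automaton models of interspecific competition for space: the effect of pattern on process. *J. Ecol.* **80** 527–534.
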